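# Landau–Ginzburg mirror symmetry for invertible polynomials: all admissible groups, and chains of weight 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fan–Jarvis–Ruan–Witten (FJRW) Frobenius algebra of $(W,G)$ is isomorphic to the orbifold Jacobian algebra of $(W^T,G^T)$, for every invertible polynomial $W$ and every admissible diagonal group $G$. For the maximal group, we prove the all-genus mirror theorem in the one case that remained open in FJRW theory, that of chains with a variable of weight $1/2$.

## 1. Introduction

An *invertible polynomial* is a sum, in disjoint sets of variables, of *atoms* of the following types [KS], with all $a_i\ge 2$:

- Fermat: $x_1^{a_1}$;
- chain: $x_1^{a_1}x_2+\dots+x_{N-1}^{a_{N-1}}x_N+x_N^{a_N}$, with $N\ge2$;
- loop: $x_1^{a_1}x_2+\dots+x_N^{a_N}x_1$, with $N\ge 2$.

We call a chain *exceptional* if $a_N=2$. A group $G$ of diagonal symmetries is *admissible* if it contains the grading element $J$.

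Krawitz [K] identified the bigraded state spaces of the A-model of $(W,G)$ and the B-model of $(W^T,G^T)$. He identified the Frobenius algebras when $G=G^{\max}$ and all weights are less than $1/2$. He conjectured that the Frobenius algebras agree for all $G$, and that for $G^{\max}$ the theories agree in all genera.

### The best previous results

1. Francis, Jarvis, Johnson and Suggs [FJJS] proved the Frobenius algebra statement under a hypothesis: every element of $G$ or $G^T$ with a nonzero sector fixes either all or none of the variables of each summand. This covers sums of Fermat and loop atoms, and single two-variable chains. It fails in general once chains occur. An example is $W^T=y_1^a+y_1y_2^2+y_2y_3^3$ with $G^T=\langle(1,-1,-1)\rangle$.
2. He, Li, Shen and Webb [HLSW] proved the all-genus statement for $G^{\max}$ when $W$ has no exceptional chain. For exceptional chains even the FJRW ring was unknown, apart from special cases such as those in [FJR, FJJS, LLSS].
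3. He, Polishchuk, Shen and Vaintrob [HPSV] treated all invertible $W$ with $G^{\max}$, using the matrix factorization theory of [PV] in place of FJRW theory. The equivalence of these two A-models is conjectural in general.
4. Basalaev [B] proved a Frobenius manifold isomorphism with nontrivial $G^T$ for ADE singularities.

### New results

Let $A(W,G)$ be the Frobenius algebra of the original FJRW theory [FJR]. Let $B(W^T,G^T)$ be the orbifold Jacobian algebra of [BTW]. This is the version of Krawitz's B-model that keeps track of Koszul signs. It is isomorphic to the Hochschild cohomology of the category of $G^T$-equivariant matrix factorizations of $W^T$ [Sh, BT].

**Theorem A.** *For every invertible polynomial $W$ and every admissible group $G$, there is an isomorphism of bigraded Frobenius algebras*
$$B(W^T,G^T)\cong A(W,G).$$

**Theorem B.** *For every invertible polynomial $W$, including those with exceptional chains, the FJRW theory of $(W,G^{\max})$ agrees in all genera with the Saito–Givental theory of $W^T$ for a suitable primitive form.*

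As usual, the B-model trace is the residue up to a nonzero normalizing constant. These theorems prove both conjectures of [K] for invertible polynomials. We make no claim about higher correlators for non-maximal groups.

### Method

The missing structure constants have broad insertions, so the concavity and index-zero axioms do not compute them. We show instead that each isotypic part of the state space is a free module over the Jacobian algebra of a fixed locus. We deform the product and apply a selection rule to the doubled polynomial $W\oplus W$. The isotypic part then becomes a module of maximal depth over a power series ring, so it is free by the Auslander–Buchsbaum formula. Exceptional chains reduce to non-maximal groups by completing the square.

The device in §5 of passing to a product group comes from [FJJS]. Proposition 2 is a variant of the reconstruction theorems of [HLSW, HPSV], with a short direct proof. The argument in §6 is modelled on the relation between $D_{k+1}$ and $A_{2k-1}/\mathbb Z_2$; see [BTW].

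## 2. Setting and quoted results

### 2.1. Groups

Let $W$ have $N$ variables, exponent matrix $E$ and weights $q_j$. Put $f=W^T\in\mathbb C[y_1,\dots,y_N]$, with weights $p_j$. Put $\Gamma=G^{\max}$ and
$$\hat c=\sum(1-2q_j)=\sum(1-2p_j).$$
The columns of $E^{-1}$ give generators $\rho_1,\dots,\rho_N$ of $\Gamma$, and $J=\prod\rho_j$. We write $\rho^\alpha=\prod\rho_j^{\alpha_j}$. Then $\rho^\alpha=1$ for each monomial $y^\alpha$ of $f$.

We identify the character group $\widehat\Gamma$ with the diagonal symmetry group of $f$, letting $\chi$ act on $y_j$ by $\chi(\rho_j)$. Then $G^T=\{\chi:\chi|_G=1\}$. Call $\chi$ *special* if $\chi(J)=1$, that is, if $\ker\chi$ is admissible. Put
$$F(\chi)=\{j:\chi(\rho_j)=1\},\qquad f_\chi=f|_{y_j=0\ (j\notin F(\chi))},\qquad J_\chi=\prod_{j\in F(\chi)}\rho_j .$$

### 2.2. The A-model

For $g\in\Gamma$ let $N_g=\dim\operatorname{Fix}g$. Let $U_{\chi,g}$ be the $\chi$-isotypic part of $H^{N_g}(\operatorname{Fix}g,W_g^\infty;\mathbb C)$, with $\Gamma$ acting by pullback. Its elements have *sector* $g$, parity $N_g$, and degree $N_g/2+\operatorname{age}(g)-\sum q_j$. Put $U_\chi=\bigoplus_gU_{\chi,g}$. Then
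$$A(W,G)=\bigoplus_{\chi\in G^T,\ g\in G}U_{\chi,g}.$$
Each $U_{\chi,g}$ is the tensor product of the corresponding spaces for the atoms. We use two elementary facts.

**(F1)** If $U_{\chi,g}\ne0$, then $\chi(g)=1$. Indeed, $g$ acts trivially on $\operatorname{Fix}g$.

**(F2)** If $W$ is an atom, $\chi\neq1$ and $U_{\chi,g}\ne0$, then $g$ fixes $x_N$. Indeed, $g$ must fix some $x_j$, and then it fixes $x_{j+1},\dots,x_N$.

Write $\langle\cdots\rangle$ for primary genus-zero correlators. The next four properties are from [FJR, Proposition 2.2.8, Theorems 4.1.8 and 4.2.2].

**(A1)** $A(W,G)$ carries a cohomological field theory with flat unit $1\in U_{1,J}$. Its metric $\eta$ pairs $U_{\chi,g}$ perfectly with $U_{\chi^{-1},g^{-1}}$.

**(A2)** If $u_i\in U_{\chi_i,g_i}$ and $\langle u_1,\dots,u_n\rangle\neq0$, then
$$\prod g_i=J^{n-2},\qquad \prod\chi_i=1,\qquad \sum\deg u_i=\hat c+n-3.$$

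**(A3)** The theory of $(W_1\oplus W_2,G_1\times G_2)$ is the tensor product of the theories of the $(W_i,G_i)$.

**(A4)** Along a path of nondegenerate $G$-invariant polynomials with fixed weights, the theories are isomorphic by sector-preserving maps.

We also use the following feature of the construction.

**(A5)** A genus-zero correlator whose insertions lie in both $A(W,G)$ and $A(W,G')$ has the same value in both theories.

To see this, pass to $G\cap G'$ and assume $G\subset G'$. The virtual cycle is defined by the Witten equation on rigidified $W$-curves, which does not involve the group. So, after pairing with $G'$-invariant insertions, the cycle for $G$ is the pullback of the cycle for $G'$. In genus zero, with the sectors fixed, the map of moduli stacks is surjective, because a smooth curve carries at most one $W$-structure with given monodromies. The genus-zero classes are defined by $(\deg\mathrm{st})^{-1}\mathrm{st}_*$, where $\mathrm{st}$ is the map to $\overline M_{0,n}$. The degree of the map between the two stacks therefore cancels.

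All symmetries and tensor products obey the Koszul sign rule. These signs are suppressed in much of the literature, but they are forced: the intersection pairing is skew when $N_g$ is odd.

For an even class $\tau$ that is linear in formal variables $s$, define the deformed product by
$$\eta(u\circ_\tau u',u'')=\sum_{k\ge0}\frac1{k!}\langle u,u',u'',\tau^{\otimes k}\rangle .$$
It is associative, supercommutative and unital.

**Lemma 1.**

(i) *If $u,u',\tau$ lie in the state spaces for both $G$ and $G'$, then $u\circ_\tau u'$ is the same in both theories.*

(ii) *In the situation of (A3), the product at $\tau_1\otimes1+1\otimes\tau_2$ is the tensor product of $\circ_{\tau_1}$ and $\circ_{\tau_2}$.*

*Proof.* (i) By (A2), the product only has components in spaces $U_{\chi,g}$ with $g\in G\cap G'$ and $\chi\in G^T\cap G'^T$. These spaces and their duals belong to both theories. Apply (A5).

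(ii) This is standard (cf. [Ka]). Inserting a unit pulls a class back along a forgetful map, and the product of forgetful maps
$$\overline M_{0,3+k+l}\to\overline M_{0,3+k}\times\overline M_{0,3+l}$$
is birational. So a correlator with $k$ extra insertions $\tau_1\otimes1$ and $l$ extra insertions $1\otimes\tau_2$ is the product of the corresponding correlators of the two factors. ∎

### 2.3. The B-model

We follow [BTW; BT, §3]. Put $B_\chi=\operatorname{Jac}(f_\chi)v_\chi$. Give the element $y^\alpha v_\chi$
$$\text{sector } J_\chi\rho^\alpha,\qquad \text{parity } N-|F(\chi)|,\qquad \text{degree } \sum_j\alpha_jp_j+\sum_{j\notin F(\chi)}(\tfrac12-p_j).$$
A symmetry $\psi\in\widehat\Gamma$ acts on the sector $g$ by $\psi(gJ^{-1})$.

For an atom, $\bigoplus_\chi B_\chi$ is a $\operatorname{Jac}(f)$-algebra with unit $v_1$. If $\chi,\psi,\chi\psi$ are all nontrivial, then $v_\chi v_\psi=0$. The element $v_\chi v_{\chi^{-1}}\in\operatorname{Jac}(f)$ is nonzero. It is an explicit constant multiple of
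$$\det(\partial_i\partial_jf)_{i,j\notin F(\chi)},$$
and we will not need the constant. For general $f$, one takes the graded tensor product over the atoms. The product of elements of sectors $g,g'$ has sector $gg'J^{-1}$.

The algebra $B(f,G^T)$ is the $G^T$-invariant part of $\bigoplus_{\chi\in G^T}B_\chi$, that is, the part with sectors in $G$. It is supercommutative. Its trace is projection to $B_1$ followed by a nonzero multiple of the residue. The trace is supported in sector $J^{-1}$ and degree $\hat c$.

### 2.4. Known mirror theorems

**(K)** [K, Theorem 3.6 and its proof.] *For each $\chi$ there is a linear isomorphism $B_\chi\to U_\chi$ preserving sector, degree, parity and bidegree.*

The sum of the two bidegrees depends only on $g$, by its A-model formula. Their difference depends only on $\chi$, by its B-model formula. Hence every linear map preserving $\chi$ and the sector preserves all these gradings.

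Give $y^\alpha\in\operatorname{Jac}(f)$ the *$\Gamma$-weight* $\operatorname{wt}(y^\alpha)=\rho^\alpha$. By a *homogeneous structure* on $\operatorname{Jac}(f)$ we mean a formal Frobenius manifold with flat unit $1$, whose algebra at the origin is $\operatorname{Jac}(f)$, such that for monomials $b_i$
$$\langle b_1,\dots,b_n\rangle\ne0\ \Longrightarrow\ \sum\deg b_i=\hat c+n-3\ \text{ and }\ \prod\operatorname{wt}b_i=J^{-2}.$$
It is *trivial* if all correlators with $n\geq4$ vanish.

**(M)** *For each invertible $W$ there is a homogeneous primitive form for $f$ whose Saito Frobenius manifold $S(f)$ has the following properties, with metrics compared up to a constant.*

(a) *$S(f)$ is a homogeneous structure.*

(b) *$S(f)$ is the tensor product of the manifolds $S(f_i)$ of the atoms.*

(c) *If $W$ is a non-exceptional atom, there is a sector-preserving algebra isomorphism $\theta:\operatorname{Jac}(f)\to A(W,\Gamma)$ identifying $S(f)$ with the genus-zero FJRW theory.*

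Parts (a) and (b) follow from [HPSV, Theorems 1.2 and 1.3]. Those theorems identify $S(f)$ with the genus-zero matrix factorization theory, which satisfies the sector selection rule and the sum axiom. Part (c) is [HLSW, Theorem 1.2], which builds on [K, Theorem 4.1]; see also [HPSV, §1].

**Definition.** An atom is *good* if:

- there is a sector-preserving algebra isomorphism $\theta:\operatorname{Jac}(f)\to A(W,\Gamma)$; and
- when it is a chain, the homogeneous structure that $\theta$ induces on $\operatorname{Jac}(f)$ is nontrivial.

Non-exceptional atoms are good by (M)(c). Nontriviality holds because $S(f)$ is generically semisimple, while the Jacobian algebra of a chain is local of dimension greater than one.

We first prove Theorem A for sums of good atoms. We then use that case to prove that every atom is good.

## 3. Homogeneous structures for a chain

In this section $W$ is any chain, so
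$$f=y_1^{a_1}+y_1y_2^{a_2}+\dots+y_{N-1}y_N^{a_N}.$$
Put $R=\operatorname{Jac}(f)$. It is spanned by the monomials with $0\le\alpha_j<a_j$, and these have distinct $\Gamma$-weights [K, Lemmas 1.5 and 1.6]. So *each $\Gamma$-weight space of $R$ has dimension at most one*.

Let $I=\{j:p_j<1/2\}$. If $a_1>2$, then $I=\{1,\dots,N\}$, and we put $f_0=f$. If $a_1=2$, then $I=\{2,\dots,N\}$, and we obtain $f_0$ from $f$ by substituting $y_1=-y_2^{a_2}/2$. In both cases
$$R=\mathbb C[y_j:j\in I]/(\partial_jf_0).$$
The polynomials $\partial_jf_0$ have degree greater than $1/2$. In particular, they have no constant or linear terms.

**Proposition 2.** *Fix a homogeneous structure on $R$, and let $\tau=\sum_{j\in I}s_jy_j$. There is a constant $c$ such that*
$$(\partial_jf_0)(y)=-c\,s_j\qquad(j\in I),\tag{1}$$
*where the left side is evaluated with $\circ_\tau$. The constant $c$ determines the structure up to scaling the metric. In particular, $c=0$ if and only if the structure is trivial.*

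*Proof.* Give $s_j$ degree $1-p_j>1/2$ and $\Gamma$-weight $\rho_j^{-1}$. Let $z$ have degree $1$ and trivial $\Gamma$-weight. By homogeneity, the operators $C_j=y_j\circ_\tau$ are polynomial in $s$. The operators
$$\nabla_j=z\,\partial/\partial s_j+C_j$$
on $R[s,z]$ commute. The operator $\nabla_j$ has the same degree and $\Gamma$-weight as $y_j$.

*Step 1: the relations.* The element $(\partial_jf_0)(\nabla)1$ has degree $1-p_j<1$ and vanishes at $s=z=0$. It therefore equals $\sum_is_ir_{ij}$, where $r_{ij}\in R$ has degree $p_i-p_j$ and $\Gamma$-weight $\rho_i\rho_j^{-1}$.

Since $\Gamma$-weight spaces have dimension at most one, $y_jr_{ij}\in\mathbb Cy_i$. In degrees below $1/2$, the ring $R$ coincides with the polynomial ring. So $r_{ij}=0$ for $i\neq j$, and $r_{jj}=-c_j$ is a constant. Thus the operators
$$P_j=(\partial_jf_0)(\nabla)+c_js_j$$
annihilate $1$. So do their commutators
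$$[P_i,P_j]=z(c_j-c_i)(\partial_i\partial_jf_0)(\nabla).$$
Dividing by $z$ and setting $s=z=0$ gives $(c_j-c_i)\,\partial_i\partial_jf_0=0$ in $R$.

For $j=i+1$ this second derivative is $a_jy_j^{a_j-1}$. It is nonzero, because $R/(y_k:k\ne j)=\mathbb C[y_j]/(y_j^{a_j})$. Hence all the $c_j$ equal one constant $c$. Setting $z=0$ in $P_j1=0$ gives (1).

*Step 2: $c$ determines the $C_j$.* Let $\mathcal D$ be the algebra generated over $\mathbb C[s,z]$ by commuting symbols $\nabla_j$, with $z$ central and $[\nabla_i,s_j]=z\delta_{ij}$. Acting on $1$ gives a map
$$\mathcal D\Big/\sum_j\mathcal DP_j\longrightarrow R[s,z].$$
Modulo $(s,z)$ it is the identity of $R$. By the graded Nakayama lemma, it is surjective and its source is generated by $\dim R$ elements over $\mathbb C[s,z]$. The target is free of that rank, so the map is an isomorphism.

Two structures with the same $c$ therefore give a $\mathbb C[s,z]$-linear automorphism $T$ of $R[s,z]$. It preserves degree and $\Gamma$-weight, is the identity modulo $(s,z)$, and satisfies
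$$z\,\partial T/\partial s_j=TC_j-C_j'T .$$
Each $\Gamma$-weight space of $R$ lies in a single degree, so $T|_{s=0}$ is the identity.

Suppose $T\equiv\mathrm{id}$ modulo $(s)^m$, with $m\geq 1$. Then $z\,\partial T/\partial s_j\equiv C_j-C'_j$ modulo $(s)^m$. The right side does not involve $z$, so both sides vanish modulo $(s)^m$. Hence $T\equiv\mathrm{id}$ modulo $(s)^{m+1}$. By induction, $T=\mathrm{id}$ and $C_j=C_j'$.

*Step 3: the $C_j$ determine all correlators.* This is the argument of Kontsevich and Manin [KM]. Scale the two metrics to agree. Suppose the structures first differ in their $n$-point correlators, with $n\geq4$, and let $D$ be the difference. The WDVV equation gives
$$D(yb,b',b'',\dots)+D(y,b,b'b'',\dots)=D(b,yb',b'',\dots)+D(y,b',bb'',\dots).$$

We show by descending induction on $k$ that $D$ vanishes whenever at least $k$ arguments are generators $y_j$, $j\in I$. Step 2 gives the case $k=n-2$. For $k\le n-3$, place the $k$ generators among the dots and let $y$ be a generator. The second term on each side vanishes by induction. So we can move factors from the first argument to the second, and
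$$D(b,b',b'',\dots)=D(1,bb',b'',\dots)=0 .$$
The case $k=0$ gives $D=0$, a contradiction.

Finally, the trivial structure has $c=0$, which proves the last assertion. ∎

## 4. The isotypic parts are free modules

In §§4–5, $W$ is a sum of good atoms. We identify $R=U_1=A(W,\Gamma)$ with $\operatorname{Jac}(f)$ by the tensor product of the maps $\theta$. We normalize the B-model trace by $\operatorname{tr}(r)=\eta(r,1)$ for $r\in R$.

Fix a special character $\chi$. Let $R^{(\zeta)}$ be the sum of the sectors $g$ of $R$ with $\chi(g)=\zeta$, and put $R^\chi=R^{(1)}$. The algebra $A(W,\ker\chi)$ contains $R^\chi$, $U_\chi$ and $U_{\chi^{-1}}$.

Let $\tau$ be a linear form in formal variables $s$ with coefficients in $R^\chi$, and put $R_s=(R[[s]],\circ_\tau)$. By (A2), this ring is graded by the subspaces $R_s^{(\zeta)}=R^{(\zeta)}[[s]]$. By Lemma 1(i), $U_\chi[[s]]$ and $U_{\chi^{-1}}[[s]]$ are modules over $R_s^{(1)}$.

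**Lemma 3 (doubling).** *Let $\zeta\ne1$, $u\in R_s^{(\zeta)}$ and $u'\in R_s^{(\zeta^{-1})}$. Then $r=u\circ_\tau u'$ annihilates $U_\chi[[s]]$.*

The factors $u,u'$ do not lie in the theory for $\ker\chi$, so they do not act on $U_\chi[[s]]$ separately. Doubling gets around this.

*Proof.* Consider $W\oplus W$, with the product $\circ$ at $\tau\otimes1+1\otimes\tau$, and the admissible group
$$\widetilde G=\{(g,g')\in\Gamma\times\Gamma:\chi(g)=\chi(g')\}.$$
Its state space over $\mathbb C[[s]]$ contains $u\otimes u$, $u'\otimes u'$ and $U_\chi\otimes U_{\chi^{-1}}$.

Let $m\in U_\chi\otimes U_{\chi^{-1}}$. By (A2), $(u'\otimes u')\circ m$ has components only in spaces $U_{\chi,g}\otimes U_{\chi^{-1},g'}$ with $\chi(g)=\zeta^{-1}\ne1$. These spaces vanish by (F1). So $(u'\otimes u')\circ m=0$.

By Lemma 1, computing with the group $\Gamma\times\Gamma$, we have
$$(u\otimes u)\circ(u'\otimes u')=r\otimes r.$$
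Associativity in the theory for $\widetilde G$ now gives $(r\otimes r)\circ m=0$.

Compute this last product with the group $\ker\chi\times\ker\chi$. Lemma 1 gives $L\otimes L'=0$, where $L$ and $L'$ are the actions of $r$ on $U_\chi[[s]]$ and $U_{\chi^{-1}}[[s]]$. Since $\mathbb C[[s]]$ is a domain, one of $L,L'$ is zero. They are adjoint under the perfect pairing $\eta$, so both are zero. ∎

**Proposition 4.** *The action of $R^\chi$ on $U_\chi$ factors through the restriction map $R^\chi\twoheadrightarrow\operatorname{Jac}(f_\chi)$. The resulting $\operatorname{Jac}(f_\chi)$-module is free of rank one. It is generated by any nonzero vector of lowest degree.*

*Proof.* Atoms on which $\chi$ is trivial split off by (A3), and for them the statement is clear. So assume that $\chi$ is nontrivial on every atom. A nontrivial diagonal symmetry of a Fermat or loop atom fixes no variable, so all indices in $F(\chi)$ belong to chains. Put
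$$I_\chi=\{j\in F(\chi):p_j<1/2\},\qquad n=|I_\chi|,\qquad\tau=\sum_{j\in I_\chi}s_jy_j .$$

Let $Q$ be the quotient of $R_s$ by the ideal generated by all $R_s^{(\zeta)}$ with $\zeta\ne1$. Equivalently,
$$Q=R_s^{(1)}\Big/\sum_{\zeta\ne1}R_s^{(\zeta)}\circ_\tau R_s^{(\zeta^{-1})}.$$
By Lemma 3, $M=U_\chi[[s]]$ is a $Q$-module. Moreover,
$$Q/(s)=R/(y_j:j\notin F(\chi))=\operatorname{Jac}(f_\chi).$$
Thus $Q$ is a complete local ring, finite over $\mathbb C[[s]]$. The Jacobian algebra of a chain is generated by its variables of degree less than $1/2$. So the maximal ideal $\mathfrak m$ of $Q$ is generated by the $s_j$ and $y_j$ with $j\in I_\chi$.

By Lemma 1(ii), $R_s$ is the tensor product of the deformed rings of the atoms. So the relations (1) of each chain hold in $R_s$, with the unused parameters set to zero. The constants $c$ are nonzero because the atoms are good. Hence $s_j\in\mathfrak m^2$ for all $j\in I_\chi$. The homomorphism
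$$P=\mathbb C[[Y_j:j\in I_\chi]]\longrightarrow Q,\qquad Y_j\mapsto y_j,$$
is therefore surjective.

The $P$-module $M$ is finitely generated, and it is nonzero by (K). It is free over $\mathbb C[[s]]$, so lifts of the $s_j$ to $P$ form an $M$-regular sequence of length $n=\dim P$. By the Auslander–Buchsbaum formula, $M$ is free over the regular local ring $P$. In particular, $P\to Q$ is injective, so $P=Q$.

It follows that $U_\chi=M/(s)M$ is free over $Q/(s)=\operatorname{Jac}(f_\chi)$. Its rank is one by (K). A nonzero vector of lowest degree does not lie in the product of $U_\chi$ with the maximal ideal, so it is a generator. ∎

## 5. Theorem A for sums of good atoms

For each atom and each of its characters, (K) shows that the lowest-degree part of the isotypic space is a line. Choose a nonzero vector in that line, taking the unit for the trivial character. For a sum of atoms, let $e_\chi$ be the tensor product of the chosen vectors. Likewise, take $v_\chi$ to be the tensor product of the atomic generators. By (K), $e_\chi$ and $v_\chi$ have the same sector, degree and parity.

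**Lemma 5.** *If $\chi$ is special, then $e_\chi e_{\chi^{-1}}=\kappa(\chi)\,v_\chi v_{\chi^{-1}}$ in $R$, for some $\kappa(\chi)\ne0$.*

*Proof.* Consider the two functionals on $R$
$$r\mapsto\operatorname{tr}\big(r\,(e_\chi e_{\chi^{-1}})\big),\qquad r\mapsto\operatorname{tr}\big(r\,(v_\chi v_{\chi^{-1}})\big).$$
The second is nonzero and factors through $\operatorname{Jac}(f_\chi)$, by §2.3.

The first vanishes on $R^{(\zeta)}$ for $\zeta\neq1$. On $R^\chi$ it equals $\eta(re_\chi,e_{\chi^{-1}})$. By Proposition 4 it too factors through $\operatorname{Jac}(f_\chi)$. It is nonzero because $e_\chi$ generates $U_\chi$ and $\eta$ is perfect.

Both functionals are supported in degree
$$\hat c-2\deg v_\chi=\sum_{j\in F(\chi)}(1-2p_j).$$
This is the top degree of $\operatorname{Jac}(f_\chi)$, and the part of that degree is one-dimensional. So the functionals are proportional. The trace form on $R$ is nondegenerate, and the lemma follows. ∎

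**Lemma 6.** *The atomic vectors can be rescaled so that $\kappa(\chi)=1$ for every special character of every sum of atoms of $W$.*

*Proof.* Let $\Sigma$ be the finite set of pairs $(W_i,\chi_i)$, where $W_i$ is an atom of $W$ and $\chi_i\neq1$, together with one auxiliary pair $o=(x^2,\mathrm{sgn})$. Inverting characters defines an involution $\iota$ of $\Sigma$, and hence of $\mathbb Z^\Sigma$. Define a homomorphism
$$\delta:\mathbb Z^\Sigma\to\mathbb C^*,\qquad\delta(W_i,\chi_i)=\chi_i(J_{W_i}),$$
and put $\Lambda=\ker\delta$. Note that $\delta\circ\iota=\delta^{-1}$, that $\iota o=o$, and that $\delta(o)=-1$.

An element $m\in\Lambda\cap\mathbb N^\Sigma$ describes a sum of good atoms with a special character. Lemma 5 assigns to it a number $\kappa(m)$. This does not depend on the order of the summands, since the Koszul signs on the two sides agree. By (A3) and Lemma 1(i),
$$\kappa(m+m')=\kappa(m)\kappa(m').$$
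Supercommutativity on both sides gives $\kappa(\iota m)=\kappa(m)$. Since $\delta$ has finite image, $\Lambda\cap\mathbb N^\Sigma$ generates $\Lambda$. So $\kappa$ extends to an $\iota$-invariant homomorphism $\Lambda\to\mathbb C^*$.

Suppose $m\in\Lambda$ and $m+\iota m=0$. Since $\iota$ permutes a basis, $m=m'-\iota m'$ for some $m'\in\mathbb Z^\Sigma$. Then $\delta(m')^2=1$. Replacing $m'$ by $m'+o$ if necessary, we may assume $m'\in\Lambda$. Hence $\kappa(m)=\kappa(m')/\kappa(\iota m')=1$.

Therefore $m+\iota m\mapsto\kappa(m)$ is a well-defined homomorphism on $(1+\iota)\Lambda$. Since $\mathbb C^*$ is divisible, it extends to a homomorphism $\nu:\mathbb Z^\Sigma\to\mathbb C^*$. Divide the vector attached to each $\sigma\in\Sigma$ by $\nu(\sigma)$. This replaces $\kappa(m)$ by $\kappa(m)/\nu(m+\iota m)=1$. ∎

Fix this normalization. For special $\chi$, define
$$\Phi:B_\chi\to U_\chi,\qquad \Phi(h\,v_\chi)=h\,e_\chi\quad\big(h\in\operatorname{Jac}(f_\chi)\big).$$
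By Proposition 4 this is a bijection, and by (A2) it preserves sectors. It therefore induces a bigraded linear isomorphism $B(f,G^T)\to A(W,G)$ for each admissible $G$.

If $W$ is split into blocks of atoms and $\chi$ is special on each block, then $\Phi$ is the tensor product of the maps for the blocks. This follows from (A3) and Lemma 1(i).

**Proposition 7.** *If $W$ is a sum of good atoms, then $\Phi:B(f,G^T)\to A(W,G)$ is an isomorphism of Frobenius algebras.*

*Proof.* Since $\Phi(1)=1$, it suffices to prove
$$\operatorname{tr}(b_1b_2b_3)=\langle\Phi b_1,\Phi b_2,\Phi b_3\rangle\tag{2}$$
for nonzero monomials $b_k\in B_{\chi_k}$ with $\chi_k\in G^T$ and sectors $g_k\in G$. Both sides vanish unless $\chi_1\chi_2\chi_3=1$ and $g_1g_2g_3=J$, so assume these equalities.

On each atom, at least one $\chi_k$ is trivial. Otherwise, by (F2), all three $g_k$ would fix the last variable of that atom, whereas $J$ does not. So we can write
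$$W=W^{(1)}\oplus W^{(2)}\oplus W^{(3)}$$
with $\chi_k$ trivial on $W^{(k)}$. Blocks may be empty. Read indices modulo $3$, and use superscripts for components in the blocks. Put $\psi_k=\chi_{k+1}^{(k)}$, so that $\chi_{k+2}^{(k)}=\psi_k^{-1}$.

We claim that $\psi_k(g_l^{(k)})=1$ for all $k,l$. For $l\ne k$ this is (F1). For $l=k$, use $\chi_{k+1}(g_k)=1$, which holds because $\chi_{k+1}\in G^T$ and $g_k\in G$. The three blocks contribute to $\chi_{k+1}(g_k)$ as follows.

- Block $k+1$ contributes $1$, since $\chi_{k+1}$ is trivial there.
- Block $k+2$ contributes $1$ by (F1), since $\chi_{k+1}=\chi_k^{-1}$ there.
- Block $k$ contributes $\psi_k(g_k^{(k)})$.

This proves the claim.

Multiplying over $l$ shows that each $\psi_k$ is special. So $G'=\prod_k\ker\psi_k$ is admissible, and all three $\Phi b_k$ lie in $A(W,G')$. By (A5) and (A3), the right side of (2) factors over the blocks. The left side factors with the same Koszul sign.

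It remains to treat a single block, with special character $\psi$. After permuting the insertions, they are $r$, $hv_\psi$ and $h'v_{\psi^{-1}}$, with $r,h,h'\in R^\psi$. Computing in the theory for $\ker\psi$ and using Lemma 6, we get
$$\langle r,he_\psi,h'e_{\psi^{-1}}\rangle=\operatorname{tr}(rhh'\,e_\psi e_{\psi^{-1}})=\operatorname{tr}(rhh'\,v_\psi v_{\psi^{-1}}).$$
This is (2). ∎

## 6. Exceptional chains

**Proposition 8.** *Every exceptional chain is good.*

*Proof.* Write $W=V+x_{N-1}^ax_N+x_N^2$, where $a=a_{N-1}$ and $V=\sum_{j\le N-2}x_j^{a_j}x_{j+1}$.

*Step 1: deformation.* The polynomials
$$V+\alpha x_{N-1}^{2a}+\beta x_{N-1}^ax_N+x_N^2$$
are $\Gamma$-invariant and have the weights of $W$. Completing the square shows that they are nondegenerate on the connected set $\beta^2\neq4\alpha$. By (A4), the theory of $(W,\Gamma)$ is isomorphic to that of $(\widetilde W,\Gamma)$, where
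$$\widetilde W=W'\oplus x_N^2,\qquad W'=V+x_{N-1}^{2a}.$$
Both atoms of $\widetilde W$ are non-exceptional, hence good.

With the convention $y_0=1$, the transpose of $\widetilde W$ is $f'+t^2$, where
$$f'=\sum_{j=1}^{N-2}y_{j-1}y_j^{a_j}+y_{N-2}w^{2a}.$$
Inside the maximal group of $\widetilde W$, the group $\Gamma$ is the kernel of the character $\chi(g)=g_{N-1}^ag_N$. Let $\tilde\rho_j$ be the standard generators for $\widetilde W$. Then
$$\tilde\rho_j=\rho_j\ \ (j\le N-2),\qquad\tilde\rho_{N-1}^2=\rho_{N-1},\qquad\chi(\tilde\rho_{N-1})=\chi(\tilde\rho_N)=-1 .$$
So $\chi$ fixes the $y_j$ and negates $w$ and $t$. Proposition 7 gives a sector-preserving algebra isomorphism
$$A(W,\Gamma)\cong B(f'+t^2,\{1,\chi\})=\operatorname{Jac}(f')^\chi\oplus\big(\operatorname{Jac}(f')/(w)\big)v_\chi .$$
Here $w^2v_\chi=0$, and $v_\chi^2$ is a nonzero multiple of $y_{N-2}w^{2a-2}$.

*Step 2: the ring.* Choose $\gamma\neq0$ with $(\gamma v_\chi)^2=-a\,y_{N-2}w^{2a-2}$. Define
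$$\theta(y_j)=y_j\ \ (j\le N-2),\qquad\theta(y_{N-1})=w^2,\qquad\theta(y_N)=\gamma v_\chi .$$
For $j\le N-2$, this sends $\partial_jf$ to $\partial_jf'=0$. It also kills
$$\partial_{N-1}f=a\,y_{N-2}y_{N-1}^{a-1}+y_N^2\qquad\text{and}\qquad\partial_Nf=2y_{N-1}y_N.$$
So $\theta$ is an algebra homomorphism $\operatorname{Jac}(f)\to A(W,\Gamma)$. It is surjective, and the dimensions agree by (K), so it is an isomorphism.

For $j<N$, the sector of $\theta(y_j)$ is $J\rho_j$. The sector of $\theta(y_N)$ is $\rho_1\cdots\rho_{N-2}$, which equals $J\rho_N$ because $\rho_{N-1}\rho_N^2=1$. Thus $\theta$ preserves sectors.

*Step 3: nontriviality.* Let $R'=\operatorname{Jac}(f')$ be the state space of $\widetilde W$ with its maximal group. By (A3) and (M)(c), its Frobenius manifold is $S(f')$.

Consider the flat line $\tau=sw^2$. Since $\deg w^2\le1/2$, the parameter $s$ has degree at least $1/2$. Write the miniversal unfolding as $f'+\sum_bu_bb$, where $b$ runs over a monomial basis containing $1$ and $w^2$. The coordinate $u_b$ has degree $1-\deg b$. Flat coordinates are homogeneous and agree with the $u_b$ to first order. So on our line a term $s^k$ with $k\ge2$ can occur only in the coefficient of $b=1$, and the unfolding is $f'+sw^2$ plus a constant. Everything is graded with $\deg s>0$, so we may set $s=1$. We obtain
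$$(R',\circ_{w^2})\cong\mathbb C[y_1,\dots,y_{N-2},w]\big/\big(\partial(f'+w^2)\big).$$

The only critical point of $f'+w^2$ with $w=0$ is the origin. Since
$$\partial_w(f'+w^2)=2w(1+a\,y_{N-2}w^{2a-2}),$$
the local algebra there is $R'/(w)$, which has smaller dimension than $R'$. So there is a critical point with $w\ne0$, and changing the sign of $w$ gives another. Thus $(R',\circ_{w^2})$ has at least three maximal ideals.

Now suppose that the genus-zero theory of $(W,\Gamma)$ is trivial. By Lemma 1(i), the product $\circ_{w^2}$ on $R'^\chi$ is then the undeformed one, so $(R'^\chi,\circ_{w^2})$ is local. By (A2), it is the fixed algebra of an involution of $(R',\circ_{w^2})$. A finite group acts transitively on the maximal ideals lying over a given maximal ideal of its fixed algebra. Hence $(R',\circ_{w^2})$ has at most two maximal ideals, a contradiction. ∎

## 7. Proofs of the theorems

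**Proof of Theorem A.** Every atom is good, by §2.4 and Proposition 8. Apply Proposition 7. ∎

**Proof of Theorem B.** First let $W$ be an exceptional chain. By Proposition 8, FJRW theory gives a nontrivial homogeneous structure on $\operatorname{Jac}(f)$. The structure $S(f)$ is homogeneous by (M)(a), and it is nontrivial because it is generically semisimple. By Proposition 2, both structures have $c\neq0$.

For $\lambda\in\mathbb C^*$, with a choice of logarithm, consider the algebra automorphism $b\mapsto\lambda^{\deg b}b$. Pulling a homogeneous structure back along it multiplies the $n$-point correlators by $\lambda^{\hat c+n-3}$. It therefore multiplies $c$ by $\lambda$. Choose $\lambda$ to make the two constants equal. By Proposition 2, the two Frobenius manifolds are then isomorphic up to scaling the metric.

The same holds for non-exceptional atoms by (M)(c). It follows for every invertible $W$ by (A3) and (M)(b). The scale of the metric is absorbed by rescaling the primitive form. This proves the theorem in genus zero.

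The passage to higher genus is the standard one, used in [HLSW, HPSV]. The Frobenius manifold is homogeneous and generically semisimple. By Teleman's theorem [T], the FJRW ancestor potential at semisimple points is given by Givental's formula, which defines the Saito–Givental potential there. By Milanov's theorem [Mi], the latter extends uniquely to the origin. So the two theories agree in all genera. ∎

Together with [HPSV], Theorem B also shows that the FJRW and matrix factorization correlators of $(W,G^{\max})$ agree for every invertible $W$, up to an isomorphism of state spaces and normalization.
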